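\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\1}{\mathsf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ok}{^{\otimes k}}
\newcommand{\nus}{\nu^{\mathrm{sl}}}
\newcommand{\bq}{\bar q}
\newcommand{\bc}{\bar\chi}

\begin{document}

\title{The effective temperature of an ageing\\ spherical spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Langevin dynamics of the spherical $p$-spin model, $p\ge3$, from a uniform
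start, letting first the dimension and then time tend to infinity. At every positive temperature
below the dynamical transition we prove the two-temperature law predicted by Cugliandolo and Kurchan
in 1993, as a limit theorem for the distribution of the correlation under the response measure. We also
show that, under this measure, correlations in the ageing regime are multiplicative.
\end{abstract}

\section{Introduction}

A glass which is cooled suddenly does not reach equilibrium on observable time scales. It \emph{ages}:
the longer one waits, the more slowly it relaxes. Bouchaud's trap models~\cite{Bou} describe this by a
random walk with heavy-tailed holding times. They are well understood; see~\cite{BC} for a survey, and
Gantert, M\"orters and Wachtel~\cite{GMW} for their behaviour under a weak external force. In a trap
model, however, the traps are put in by hand. The underlying questions are how ageing arises from a
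Hamiltonian, and how an ageing system responds to a weak force.
\medskip

The standard answer in physics comes from the spherical $p$-spin model. Let $C(t,s)$ be the correlation
between the states at times $s<t$, and $R(t,s)$ the response at time $t$ to a force applied at time $s$.
In equilibrium at temperature $T$ the fluctuation-dissipation theorem gives $TR=\partial_sC$.
Cugliandolo and Kurchan~\cite{CK93} predicted that after a quench to low temperature there are explicit
constants $q,X\in(0,1)$ such that, at large times,
$$TR=\partial_sC\quad\mbox{where } C>q,\qquad\qquad TR=X\,\partial_sC\quad\mbox{where } C<q .$$
The slow degrees of freedom thus behave as if they were at the higher temperature $T/X$. This is the
basic example of an \emph{effective temperature} in glass theory~\cite{CKP}. The derivation rests on an
ansatz for the slow part of the solution, which cannot be taken for granted. Related models are expected
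to have infinitely many time scales~\cite{CK94}, and numerical work indicates that parts of the
picture fail for mixtures of $p$-spin Hamiltonians~\cite{FZ}.
\medskip

The closed equations of~\cite{CHS,CK93} for $C$ and $R$ were derived rigorously by Ben Arous, Dembo and
Guionnet~\cite{BDG06}. The closest results on their long time behaviour are the following.
\begin{itemize}
\item For $p=2$, where the dynamics can be diagonalised, ageing was proved in~\cite{BDG01}.
\item At sufficiently high temperature, Dembo, Guionnet and Mazza~\cite{DGM} proved convergence to a
stationary solution satisfying $TR=\partial_sC$.
\item Sellke~\cite{Se} proved that the energy reached by the dynamics tends to the predicted threshold
as $T\downarrow0$.
\end{itemize}
We are not aware of a proof of the two-temperature law for any $p\ge 3$.
\medskip

Our first main result, Theorem~\ref{main}, proves this law in integrated form for all $p\ge3$ and all
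positive temperatures below the dynamical transition. No ansatz is made, and time tends to infinity
without restriction to subsequences. Our second main result, Theorem~\ref{mult}, identifies the
geometry of the ageing regime. As in the solution of~\cite{CK93}, correlations multiply along the
trajectory, rather than being ultrametric.
\medskip

Several tools go back to earlier work. Lemma~\ref{entropy} is the entropy production bound of
Cugliandolo, Dean and Kurchan~\cite{CDK}. Expansions of iterative algorithms over trees are well known,
see~\cite{JP}. The bound $F\le E_\infty$ in Lemma~\ref{extremal} is a Hilbert space form of the
algorithmic threshold of~\cite{EM,HS}, and its near-optimisers resemble the output of Subag's
algorithm~\cite{Su}. The slow part of the state is the dynamical TAP magnetisation of~\cite{Bi}, and its
norm is the two-clone overlap of~\cite{BBM}. The core of the paper is the argument in
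Section~\ref{sec.slow}, which determines the response at long time lags.
\medskip

The results are stated in the next section. Theorem~\ref{main} is proved in Sections~\ref{sec.tree},
\ref{sec.fast} and~\ref{sec.slow}, and Theorem~\ref{mult} in Section~\ref{sec.mult}.

\section{Statement of the main results}

Fix an integer $p\ge3$, and put $k=p-1$ and $\xi(y)=y^p$. On the sphere $\{\sigma\in\R^N\colon|\sigma|^2=N\}$ let
$$H(\sigma)=N^{-k/2}\sum_{i_1,\ldots,i_p}J_{i_1\ldots i_p}\,\sigma_{i_1}\cdots\sigma_{i_p},$$
with independent standard Gaussian couplings. The \emph{Langevin dynamics} $(\sigma_t\colon t\ge0)$ at
temperature $T>0$ is the diffusion on the sphere with generator $T\Delta-\nabla H\cdot\nabla$. It starts
from a uniform point independent of the couplings, and its noise is the tangential projection of
$\sqrt{2T}\,dB_t$, for a Brownian motion $B$ in $\R^N$.

We use the following known facts. For $s\le t$, in probability as $N\uparrow\infty$,
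\begin{equation}\label{limit}
\frac{\sigma_t\cdot\sigma_s}N\to C(t,s),\qquad
\frac{\sigma_t\cdot B_s}{\sqrt{2T}\,N}\to\int_0^sR(t,u)\,du,\qquad -\frac{H(\sigma_t)}N\to e(t).
\end{equation}
Here $C$ is symmetric, $C(t,t)=R(t,t)=1$ and, for $t>s$,
\begin{align}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,du,\label{eqR}\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,du+\int_0^s\xi'(C(t,u))R(s,u)\,du,\label{eqC}
\end{align}
where
\begin{equation}\label{eqmu}
\Sigma=\xi''(C)R,\qquad \mu(t)=T+p\,e(t),\qquad e(t)=\int_0^t\xi'(C(t,u))R(t,u)\,du .
\end{equation}
This system has a unique continuous solution, and it satisfies $0\le C\le1$ and $R>0$; see
\cite[Proposition~1.1]{DGM}. The convergence~\eqref{limit} is proved for a soft spherical constraint
in~\cite{BDG06} and, including the energy, in~\cite{DS}. The approximation which transfers it to the
sphere is proved in~\cite{Se}. These papers use a different unit of time.

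The \emph{dynamical transition temperature} $T_d$ is given by
$$T_d^2=\frac{p\,(p-2)^{p-2}}{(p-1)^{p-1}} .$$
For $0<T<T_d$ let $q$ be the largest solution in $(0,1)$ of $\xi''(q)(1-q)^2=T^2$, and put
$$X=\frac{(p-2)(1-q)}{q}\in(0,1).$$

\begin{theorem}[Effective temperature]\label{main}
Let $p\ge3$ and $0<T<T_d$. For every continuous $\varphi\colon[0,1]\to\R$,
$$\lim_{t\uparrow\infty}\int_0^t\varphi(C(t,s))\,R(t,s)\,ds
=\frac1T\int_q^1\varphi(y)\,dy+\frac XT\int_0^q\varphi(y)\,dy .$$
\end{theorem}

\begin{remark}
Let $X(y)=1$ for $y>q$ and $X(y)=X$ for $y\le q$. As $C(t,0)\to0$ by Lemma~\ref{slowpart}, the theorem says that
$$\int_0^t\varphi(C(t,s))\,\big[TR(t,s)-X(C(t,s))\,\partial_sC(t,s)\big]\,ds\longrightarrow0 .$$
Describing the fluctuation-dissipation ratio by such integrals is the approach of~\cite{FMPP}. Taking
$\varphi=1$ shows that the susceptibility $\int_0^tR(t,s)\,ds$ converges to $(p-1)(1-q)/T$.
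\end{remark}

\begin{theorem}[Multiplicative ageing]\label{mult}
Let $p\ge3$ and $0<T<T_d$, and let $D_t$ be the set of $(u,v)\in[0,t]^2$ with $C(t,u)\le C(t,v)\le q$. Then
$$\lim_{t\uparrow\infty}\iint_{D_t}\big|\,q\,C(t,u)-C(t,v)\,C(v,u)\big|\,R(t,u)R(t,v)\,du\,dv=0 .$$
\end{theorem}

\begin{remark}
By Theorem~\ref{main} the mass of $D_t$ converges to $(Xq/T)^2/2>0$. The identity in Theorem~\ref{mult} is
the one satisfied by the form $C(t,s)=q\,h(s)/h(t)$ of the solution of~\cite{CK93}.
\end{remark}

\begin{remark}
The physics literature assumes that $C(t,\cdot)$ is increasing. Under this assumption
Theorem~\ref{main} gives uniform convergence of the plot of $T\int_s^tR(t,u)\,du$ against $C(t,s)$ to two
straight segments, of slopes $-1$ and $-X$. We do not use or prove this monotonicity. We also do not prove
pointwise convergence of $R/\partial_sC$, or determine the function~$h$.
\end{remark}

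Throughout, $K$, $c$ and $\kappa$ are positive constants which depend only on $p$ and $T$ and may change
from line to line. We write $\chi(t,s)=\int_s^tR(t,u)\,du$ and $\chi_*=(1-q)/T$, so that $\xi''(q)\chi_*^2=1$.

\section{Proof of Theorem~\ref{main}: a representation by trees}\label{sec.tree}

The first step is to realise $C$ as the Gram kernel of a curve in a Hilbert space, on which the energy
is a polynomial. We then show that near-maximisers of this polynomial are rigid: any two of them are
parallel up to some height and orthogonal above it.
\medskip

Let $\cH_0=\R e_0\oplus L^2(0,\infty)$. Consider the finite rooted ordered trees in which every vertex has
$0$ or $k$ children. To a tree with $m$ leaves attach a copy of $\cH_0^{\otimes m}$, and let $\cH$ be the
orthogonal sum of these spaces. It is an $L^2$ space, so we can speak of nonnegative vectors. Joining $k$
trees at a new root defines an isometry $U\colon\cH\ok\to\cH$ with range $\cH_0^\perp$.

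Let $P_h$ be the projection on the trees of height at most $h$, with $P_h=0$ for $h<0$. Let $\Pi_s$ be the
projection which, at every leaf, fixes $e_0$ and multiplies functions by $\1_{[0,s]}$. Then
$$P_hU=UP_{h-1}\ok,\qquad \Pi_sU=U\Pi_s\ok,$$
and $U$, $P_h$, $1-P_h$, $\Pi_s$, $1-\Pi_s$ all preserve nonnegativity. Define
$$F(z)=\sqrt p\,\ip{z}{Uz\ok},\qquad E_\infty=2\sqrt{k/p}.$$

\begin{lemma}\label{repr}
There are nonnegative vectors $x(t)\in\cH$ with $\ip{x(t)}{x(s)}=C(t,s)$ and
\begin{equation}\label{eqx}
x(t)=R(t,0)e_0+\sqrt{2T}\,R(t,\cdot)\1_{[0,t]}+\sqrt p\int_0^tR(t,u)\,Ux(u)\ok\,du .
\end{equation}
Moreover $F(x(t))=e(t)$, and $\Pi_sx(t)=x(t)$ for $t\le s$.
\end{lemma}

\begin{proof}
Let $C_0(t,s)=R(t,0)R(s,0)+2T\int_0^{s\wedge t}R(t,u)R(s,u)\,du$ and
$$\tilde C(t,s)=C_0(t,s)+\int_0^t\!\!\int_0^sR(t,u)R(s,v)\,\xi'(C(u,v))\,dv\,du .$$
By~\eqref{eqR}, $\tilde C$ satisfies~\eqref{eqC}, read as a linear equation with given $\mu$, $\Sigma$ and last term, and
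$$\frac12\frac{d}{dt}\tilde C(t,t)=T-\mu(t)\tilde C(t,t)+\int_0^t\Sigma(t,u)\tilde C(u,t)\,du+e(t).$$
By~\eqref{eqmu} the last equation also holds for $C$, so $\tilde C=C$ by Gronwall's lemma.

Equation~\eqref{eqx} defines $P_hx$ recursively in $h$. The Gram kernels $C_h$ of $P_hx$ are obtained by
iterating the formula for $\tilde C$, starting from $C_0$. Hence they increase and are bounded by $C$. Their
limit solves the same Volterra equation as $C$, and therefore equals $C$. The last two claims follow from~\eqref{eqx}.
\end{proof}

For a unit vector $z$ let $d(z)=E_\infty-F(z)$ and $a_h=|P_hz|^2$. With $\omega(a)=\sqrt k\,a^{(k-1)/2}$ put
$$\Omega z=\sum_{h\ge0}\omega(a_{h-1})\,(P_h-P_{h-1})z .$$

\begin{lemma}\label{extremal}
For every unit vector $z$ we have $d(z)\ge0$,
$$|\Omega z-Uz\ok|^2\le Kd(z)\qquad\mbox{and}\qquad \max_{h\ge0}\,(a_h-a_{h-1})\le Kd(z)^{1/p}.$$
\end{lemma}

\begin{proof}
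Let $z_h$ and $y_h$ be the components of height $h$ of $z$ and $Uz\ok$, and let $\omega_h=\omega(a_{h-1})$. Then
$$|y_h|^2=a_{h-1}^k-a_{h-2}^k=\int_{a_{h-2}}^{a_{h-1}}\omega^2\le\omega_h\int_{a_{h-2}}^{a_{h-1}}\omega .$$
If $\omega_h=0$ then $y_h=0$. Otherwise
$2\ip{z_h}{y_h}=\omega_h|z_h|^2+\omega_h^{-1}|y_h|^2-\omega_h^{-1}|\omega_hz_h-y_h|^2$.
Summing over $h$ and using $\int_0^1\omega=E_\infty/\sqrt p$ gives
$$\frac{2d(z)}{\sqrt p}\ge\sum_h\int_{a_{h-1}}^{a_h}\big(\omega(a)-\omega_h\big)\,da
+\sum_{h\colon\omega_h>0}\frac{|\omega_hz_h-y_h|^2}{\omega_h}.$$
Each integral is at least $c(a_h-a_{h-1})^p$, and $\omega_h\le\sqrt k$.
\end{proof}

In particular $F(z)\le E_\infty|z|^p$ for all $z\in\cH$, and $T\le\mu(t)\le T+pE_\infty$.

\begin{lemma}\label{pair}
Let $z,z'$ be nonnegative unit vectors with $d(z),d(z')\le d$. There is $h\ge-1$ such that, with
$b=|P_hz|$ and $b'=|P_hz'|$,
$$|b'P_hz-bP_hz'|+\ip{(1-P_h)z}{z'}+|\ip z{z'}-bb'|\le Kd^\kappa .$$
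\end{lemma}

\begin{proof}
We may assume that $d$ is small. Let $a'_h=|P_hz'|^2$ and $w_h=\ip{P_hz}{z'}$. The sequence $w_h$ increases to
$w=\ip z{z'}$, with increments at most $Kd^{1/p}$. By Lemma~\ref{extremal},
$\ip{\Omega z}{\Omega z'}=w^k+O(\sqrt d)$. Comparing with a Riemann sum for $w^k$ we get
$$\sum_h\big[(a_{h-1}a'_{h-1})^{(k-1)/2}-w_{h-1}^{k-1}\big](w_h-w_{h-1})\le Kd^{1/p},$$
and all terms are nonnegative. Put $\epsilon=d^{1/(2p)}$. If $w\le2\epsilon$ take $h=-1$. Otherwise the indices
$j$ with $w_{j-1}\ge w-2\epsilon$ carry increments of total size at least $\epsilon$. For one of them the square
bracket is at most $K\epsilon$, and we take $h=j-1$. Then $bb'-w_h\le K\epsilon^{1/(k-1)}$, and it remains to note that
$|b'P_hz-bP_hz'|^2=2bb'(bb'-w_h)$.
\end{proof}

\section{Proof of Theorem~\ref{main}: short time lags}\label{sec.fast}

In this section we split $x(t)$ into a fast thermal part and a slow part $\sqrt q\,z(t)$, and show that
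$z(t)$ nearly maximises $F$. It is essential that the errors are polynomial in a local measure of the
entropy production, because we have no rate of convergence in terms of $t$ itself.

\begin{lemma}\label{entropy}
There is a nonnegative $\varepsilon\in L^2(0,\infty)$ such that, for $s\le s'\le t$,
$$\Big|C(t,s')-C(t,s)-T\int_s^{s'}R(t,u)\,du\Big|+|\mu(s')-\mu(s)|\le\int_s^{s'}\varepsilon(u)\,du .$$
\end{lemma}

\begin{proof}
Fix $N$ and the couplings. Let $\mathcal A$ be the generator, $f_u$ the density of $\sigma_u$ with respect to the Gibbs
measure $\pi$, and $v_u=-T\nabla\log f_u(\sigma_u)$. The entropy $\int f_u\log f_u\,d\pi$ is nonnegative, has derivative
$-\me|v_u|^2/T$, and is at most $2\max|H|/T$ at time zero. Integration by parts gives, for smooth functions
evaluated at $\sigma_u$,
$$\me[\phi\,\mathcal A\psi]=-T\,\me[\nabla\phi\cdot\nabla\psi]+\me[\phi\,\nabla\psi\cdot v_u].$$
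With $\phi=1$ this yields $\frac d{du}\me H(\sigma_u)=\me[\nabla H\cdot v_u]$. Next let $\psi$ be the $i$th coordinate and
$\phi_u=e^{(t-u)\mathcal A}\psi$. By It\^o's formula,
$$\frac d{du}\me[\sigma_t^i\sigma^i_u]=\me[\phi_u\mathcal A\psi+2T\nabla\phi_u\cdot\nabla\psi],\qquad
\frac d{du}\me[\sigma_t^iB_u^i]=\sqrt{2T}\,\me[\nabla\phi_u\cdot\nabla\psi].$$
Hence $\frac d{du}\me[\sigma_t\cdot\sigma_u-\sqrt{T/2}\,\sigma_t\cdot B_u]=\me[\sigma_t\cdot v_u]$.

Now average over the couplings. By the standard bound $\me\max(|H|+|\nabla H|^2)\le KN$, the functions
$u\mapsto(\me|v_u|^2/N)^{1/2}$ are bounded in $L^2(0,\infty)$. Let $\varepsilon$ be a large multiple of a weak limit point. The
variables in~\eqref{limit} have bounded second moments, so the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

For $\ell\ge1$ call $t$ \emph{$\ell$-quiet} if $t\ge\ell$ and $\int_{t-\ell}^{t+\ell}\varepsilon\le\ell^{-2}$. Let $\ell(t)$ be the largest
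such $\ell$, or $1$ if there is none. Then $\ell(t)\to\infty$, and $\ell(u)\ge\ell(t)/2$ if $|u-t|\le\ell(t)/2$. If $t\ge\ell$ is
not $\ell$-quiet, then $\int_{t-\ell}^{t+\ell}\varepsilon^2\ge\ell^{-5}/2$. Hence
\begin{equation}\label{cover}
\{t\colon\ell(t)<\ell\}\mbox{ is covered by }K\ell^6\mbox{ intervals of length one.}
\end{equation}
If $t$ is $\ell$-quiet, $t-\ell\le u\le v\le t$ and $\varphi$ is continuous, then
\begin{equation}\label{subst}
T\int_u^v\varphi(C(v,w))R(v,w)\,dw=\int_{C(v,u)}^1\varphi(y)\,dy+O(\|\varphi\|_\infty\ell^{-2}).
\end{equation}

Define
$$\Gamma(\chi)=\frac{\xi'(1)-\xi'((1-T\chi)_+)}T,\qquad g(y)=\frac T{1-y}+\frac{\xi'(1)-\xi'(y)}T .$$
The derivative $g'(y)$ has the sign of $T^2-\xi''(y)(1-y)^2$. The function $\xi''(y)(1-y)^2$ increases up to
$y=(p-2)/p$ and has negative derivative from there to $1$. At $y=(p-2)/(p-1)$ it equals $T_d^2$, and at this point
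$g(y)-g(0)=y(T^2-T_d^2)/(T(1-y))<0$. It follows that $q>(p-2)/(p-1)$, that $q$ is the unique minimiser
of $g$ on $[0,1)$, that $g''(q)>0$, and that $g'(y)\ge c(y-q)$ on $[q,1)$.

In the next two lemmas $t$ is $\ell$-quiet and $\ell$ is large. Put $\mu=\mu(t)$ and $\delta=(g(q)-\mu)_+$. Let $\bq\in[q,1)$ solve
$g(\bq)=\mu+\delta$, and let $\bc=(1-\bq)/T\ge c$. The function
$$G(\chi)=1-\mu\chi+\Gamma(\chi)\chi$$
equals $\chi\,(g(1-T\chi)-\mu)$ on $(0,1/T]$. Therefore, for a small $c_0>0$,
\begin{equation}\label{margin}
G(\chi)\ge c\big(\delta+(\bc-\chi)^2\big)\qquad\mbox{on $[0,\bc]$, and on $[0,1/T+c_0]$ if $\delta>0$.}
\end{equation}

\begin{lemma}\label{plateau}
There is $a\in(0,1/4)$, depending only on $p$ and $T$, such that $\delta\le K\ell^{-a}$ and
$$|C(v,u)-\bq|\le K(1+v-u)^{-a}\qquad\mbox{for } t-\ell^{a/4}\le u\le v\le t .$$
\end{lemma}

\begin{proof}
By~\eqref{eqR},
\begin{equation}\label{eqchi}
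\partial_v\chi(v,u)=1-\mu(v)\chi(v,u)+\int_u^v\Sigma(v,w)\chi(w,u)\,dw .
\end{equation}
On $[t-\ell,t]$, up to errors $O(\ell^{-2})$, we have $\mu(v)=\mu$, $C(v,u)=1-T\chi(v,u)$ and
$\int_u^v\Sigma(v,w)\,dw=\Gamma(\chi(v,u))$. Let
$$\phi(\tau)=\bc\big(1-(1+\tau)^{-a}\big)+\delta\big((1+\tau)^a-1\big),\qquad \psi(\tau)=(1+\tau)^{-a}+\delta(1+\tau)^a,$$
and consider only lags $\tau\le\ell$ with $\phi(\tau)\le1/T+c_0$. By~\eqref{margin}, $G(\phi)\ge c\psi^2$. For $r\le\tau$ we have
$\phi'(r)\le Ka\,\psi(\tau)(1+\tau)^a(1+r)^{-1-a}$. This gives $\phi'\le Ka\psi^2$ and
$$\int_0^\tau\big(\phi(\tau)-\phi(\tau-r)\big)\phi'(r)\,dr\le2\sup_{[\tau/2,\tau]}\phi'\cdot\int_0^\tau r\phi'(r)\,dr\le Ka^2\psi(\tau)^2,$$
with constants independent of $a$.

We claim that $\chi(v,u)>\phi(v-u)-\ell^{-2}$ on $[t-\ell,t]$. Otherwise take the first $v$ at which equality holds for some
$u$, and put $\tau=v-u$. Then~\eqref{eqchi} and Fubini's theorem give
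$$\phi'(\tau)\ge1-\mu\phi(\tau)+\int_0^\tau\Gamma(\phi(\tau-r))\phi'(r)\,dr-K\ell^{-2}\ge(c-Ka^2)\psi(\tau)^2-K\ell^{-2}.$$
As $\psi^2\ge(1+\ell)^{-1/2}$, this is impossible if $a$ is small and $\ell$ large. Since $C\ge0$, the claim forces
$\phi(\ell)<1/T+c_0$, so $\delta\le K\ell^{-a}$. It also gives the required upper bound on $C$.

For the lower bound compare $\chi(v,u)$ with $\phi_+=\bc+(v-u)\ell^{-3a/4}$, for $v-u\le\ell^{a/4}$. At a first contact,
\eqref{eqchi} gives $\ell^{-3a/4}\le G(\phi_+)+K\ell^{-2}$. But $g'(\bq)\ge0$ implies
$G(\phi_+)\le K(\delta+(\phi_+-\bc)^2)\le K\ell^{-a}$. So there is no contact, and $C(v,u)\ge\bq-K\ell^{-a/2}$.
\end{proof}

\begin{lemma}\label{clones}
For $t-\ell^{a/4}\le s\le v\le t$ we have $|\Pi_sx(v)|^2\le\bq+K(1+v-s)^{-a/4}$.
\end{lemma}

\begin{proof}
Let $Q(v,u)=\ip{\Pi_sx(v)}{\Pi_sx(u)}$ and $D=C-Q\ge0$. By~\eqref{eqx}, for $v,v'\ge s$,
\begin{align*}
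D(v,v')&=2T\int_s^{v\wedge v'}R(v,u)R(v',u)\,du\\
&\quad+\int_s^v\!\!\int_s^{v'}R(v,u)R(v',u')\,\big[\xi'(C)-\xi'(Q)\big](u,u')\,du'\,du .
\end{align*}
Differentiating with the help of~\eqref{eqR},
\begin{equation}\label{eqD}
\frac12\frac d{dv}D(v,v)=T-\mu(v)D(v,v)+\int_s^vR(v,u)\big[\xi''(C)D+\xi'(C)-\xi'(Q)\big](v,u)\,du .
\end{equation}
Let $Y(\tau)=\bq+A(1+\tau)^{-a/4}$ with $A$ large. Suppose that $v=s+\tau$ is the first time at which
$Q(v,v)=Y(\tau)=:y$. Then $(1+\tau)^{a/4}\ge A$, and $Q(v,u)\le C(v,u)\wedge Y(u-s)$. Hence the square bracket
in~\eqref{eqD} is at least $\Phi_{Y(u-s)}(C(v,u))$, where
$$\Phi_y(w)=\xi''(w)(w-y)_++(\xi'(w)-\xi'(y))_+ .$$
Restrict the integral to $u\ge v-\tau^{1/4}$, where $Y(u-s)\le y+K(y-\bq)\tau^{-3/4}$. By Lemma~\ref{plateau},
$C(v,v-\tau^{1/4})\le y$. Since $\int_y^1\Phi_y=(1-y)(\xi'(1)-\xi'(y))$, we see from~\eqref{subst} that the right side of~\eqref{eqD} is at least
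$$T\,G\big((1-y)/T\big)-K(y-\bq)\tau^{-3/4}-K\ell^{-2}.$$
The first term is at least $c(y-\bq)^2$ by~\eqref{margin}. The left side of~\eqref{eqD} is at most $-Y'(\tau)\le(y-\bq)/\tau$.
This is a contradiction for large $A$.
\end{proof}

Put $\tau(t)=\ell(t)^{a/8}$, and let $z(t)$ be the unit vector in the direction of $\Pi_{t-\tau(t)}x(t)$, with $z(t)=x(t)$ for $t<1$.
Let $m_\tau(t)$ be the average of $x$ over $[t-2\tau,t-\tau]$, where $x=0$ at negative times.

\begin{proposition}\label{fast}
For all large $t$, all $1\le\tau\le\tau(t)$ and all $u\in[t-\tau(t),t]$,
\begin{gather*}
|\mu(t)-g(q)|+d(z(t))\le K\ell(t)^{-\kappa},\qquad |C(t,t-\tau)-q|+|\chi(t,t-\tau)-\chi_*|\le K\tau^{-\kappa},\\
|m_\tau(u)-\sqrt q\,z(t)|+|\Pi_{u-\tau}x(u)-\sqrt q\,z(t)|\le K\tau^{-\kappa}.
\end{gather*}
\end{proposition}

\begin{proof}
Take $\ell=\ell(t)$. By Lemma~\ref{plateau}, $\ip{m_\tau(u)}{x(w)}=\bq+O(\tau^{-a})$ for all $w\in[t-3\tau(t),t]$. Hence
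$|m_\tau(u)|^2=\bq+O(\tau^{-a})$ and $|m_\tau(u)-m_{\tau(t)}(t)|^2\le K\tau^{-a}$. As $\Pi_{u-\tau}$ fixes $m_\tau(u)$,
Lemma~\ref{clones} gives $|\Pi_{u-\tau}x(u)-m_\tau(u)|^2\le K\tau^{-a/4}$.

Now let $s=t-\tau(t)$ and $m=\Pi_sx(t)$. By~\eqref{eqx},
$$F(m)=e(t)-\int_s^tR(t,w)\big[\xi'(C(t,w))-\xi'(\ip m{x(w)})\big]\,dw .$$
We insert $p\,e(t)=g(\bq)-\delta-T$ and use~\eqref{subst}. Up to errors $O(\tau(t)^{-a/8})$ we get $|m|^2=\bq$ and
$$pF(m)=g(\bq)-T-\frac{p(1-\bq^p)}T+p\,\xi'(\bq)\bc=\bq\big(\bc^{-1}+\xi''(\bq)\bc\big).$$
Since $pE_\infty\bq^{p/2}=2\bq\,\xi''(\bq)^{1/2}$, it follows that
$$p\big(E_\infty|m|^p-F(m)\big)+\bq\big(\bc^{-1/2}-(\xi''(\bq)\bc)^{1/2}\big)^2=O(\tau(t)^{-a/8}).$$
Both terms are nonnegative. The first controls $d(z(t))$. The second controls $g'(\bq)$, and hence $\bq-q$. All claims follow.
\end{proof}

Let $\nu(t,du)=\chi_*^{-1}R(t,u)\,du$ on $[0,t]$. Its restriction $\nus(t,\cdot)$ to $[0,t-\tau(t)]$ is the \emph{slow} part. The rest is the
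\emph{fast} part, which has mass $1+O(\ell(t)^{-\kappa})$. Write $\hat x=x/\sqrt q$, and note that
$\chi_*\Sigma(t,u)\,du=(C(t,u)/q)^{k-1}\nu(t,du)$.

\begin{lemma}\label{slowpart}
For large $t$, up to errors $O(\ell(t)^{-\kappa})$,
\begin{itemize}
\item[(a)] $\int_0^{t-\tau(t)}R(t,u)^2\,du=0$, $C(t,0)=0$, and $z(u)=z(t)$ for $u\in[t-\tau(t),t]$;
\item[(b)] $z(t)\ok+\int\hat x(u)\ok\,\nus(t,du)=\sqrt k\,U^*z(t)$.
\end{itemize}
Moreover, for all $u$, up to errors $O((\ell(t)\wedge\ell(u))^{-\kappa})$,
\begin{itemize}
\item[(c)] $\ip{\hat x(u)}A=\ip{z(u)}A$ whenever $0\le A\le z(t)$;
\item[(d)] $C(t,u)\ge q\ip{z(t)}{z(u)}$, with equality if $u\le t-\tau(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=t-\tau(t)$. By Lemma~\ref{extremal}, $|P_0\Pi_sx(t)|\le K\ell(t)^{-\kappa}$. With~\eqref{eqx} this gives the first two claims in~(a),
and the third follows from Proposition~\ref{fast}.

For~(b) use $U^*\Pi_sx(t)=\sqrt p\int R(t,u)(\Pi_sx(u))\ok\,du$. We have $\Pi_sx(u)=x(u)$ for $u\le s$, while $\Pi_sx(u)$ is close to $\sqrt q\,z(t)$ for
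$u\ge t-\tau(t)/2$. The remaining times have mass $O(\ell(t)^{-\kappa})$. Finally $\sqrt p\,\chi_*q^{(k-1)/2}=k^{-1/2}$.

For~(c) note that $(1-\Pi_{u-\tau(u)})x(u)$ is nonnegative, so it suffices to treat $A=z(t)$. Let $\tau$ be a sufficiently small power of $\ell(t)\wedge\ell(u)$.
If $u\le s$, Lemma~\ref{entropy} gives
$$\big|\ip{x(u)-m_\tau(u)}{\Pi_sx(t)}\big|\le\int_{u-2\tau}^u\big(TR(t,w)+\varepsilon(w)\big)\,dw,$$
which is polynomially small by~(a) and the Cauchy--Schwarz inequality. If $u>s$, then $\sqrt q\,z(t)$ is close to $m_\tau(u\wedge t)$, which is fixed by
$\Pi_{u-\tau}$. In both cases Proposition~\ref{fast} gives~(c).

Part~(d) follows from~(c), since $C(t,u)\ge\ip{\Pi_sx(t)}{x(u)}$, with equality for $u\le s$.
\end{proof}

\section{Proof of Theorem~\ref{main}: long time lags}\label{sec.slow}

Apply Lemma~\ref{pair} to $z(v)$ and $z(u)$, with the bound on $d$ from Proposition~\ref{fast}. Let $h(v,u)$ be the smallest
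admissible height, and $b(v,u)$, $b'(v,u)$ the corresponding norms. If $b'=1$, then $z(u)$ is a normalised truncation of $z(v)$. If $b'<1$, we think of
$u$ as lying on a side branch. Lemma~\ref{slowpart}\,(b) controls the law of $b$ under $(b')^k\nus(v,du)$, and the real task is to show that side
branches carry no response.

The idea is as follows. The response near a given branching point is bounded by the law of a long Markov chain. This chain descends to the branching
point unless it keeps entering new side branches. If it does, it has so many possible endpoints that, by~\eqref{cover}, most of them are
much quieter than the time we started from. This allows an induction on quietness.
\medskip

We fix conventions relative to a large number $\ell$. Put
$$L=\log\ell,\qquad\vartheta=e^{-\sqrt L},\qquad n=\lfloor L^{1/4}\rfloor,\qquad\eta=1/L .$$
A quantity is \emph{negligible} if it is $O(\ell^{-\kappa})$ for some $\kappa=\kappa(p,T)>0$. It stays negligible when multiplied by $\ell^{o(1)}$. We write
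$\approx$ and $\preceq$ for equality and inequality up to a negligible additive error. A time $u$ is \emph{quiet} if $\ell(u)\ge\ell^{\kappa_1}$. By~\eqref{cover}, Lemma~\ref{slowpart}\,(a) and the
Cauchy--Schwarz inequality we can fix $\kappa_1\in(0,1)$ so small that
\begin{equation}\label{nonquiet}
\nu(v,\{u\mbox{ not quiet}\})\approx0\qquad\mbox{whenever }\ell(v)\ge\ell/2 .
\end{equation}

\begin{lemma}\label{window}
Let $v$ be quiet and $\vartheta^3\le\beta_1\le\beta_2\le1$. With $b=b(v,u)$ and $b'=b'(v,u)$,
$$\int(b'/b)^k\,\1\{u\mbox{ quiet},\ \beta_1\le b\le\beta_2,\ b'\ge\vartheta^3\}\,\nus(v,du)\preceq\beta_1^{1-k}-\beta_2^{1-k}.$$
\end{lemma}

\begin{proof}
Write $z=z(v)$, and let $\varrho=\ell^{-\kappa'}$ with $\kappa'$ sufficiently small. By Lemma~\ref{extremal} there are heights $h<h'$ at which $|P_hz|$ and $|P_{h'}z|$ are within
$\varrho/10$ of $\beta_1-2\varrho$ and $\beta_1-\varrho$. Let $A_1$ be the multiple of $(P_{h'}-P_h)z$ with $\ip z{A_1}=1$. Define $A_2$ in the same way
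from $\beta_2+\varrho$ and $\beta_2+2\varrho$ if $\beta_2\le1-3\varrho$, and put $A_2=0$ otherwise. We have $0\le A_i\le\varrho^{-2}z$.

Let $\Theta$ be a nonzero tensor product of $k$ of these vectors, and $i$ the largest index which occurs in it. Then
$\ip{\Omega z}{U\Theta}\approx\ip{z\ok}\Theta=1$. On the heights which carry $U\Theta$, the weights defining $\Omega z$ are $\approx\sqrt k\beta_i^{k-1}$. Hence
$\sqrt k\ip{U^*z}\Theta\approx\beta_i^{1-k}$.

Put $f_i(u)=\ip{\hat x(u)}{A_i}\ge0$. By Young's inequality,
$$Y=f_1^k-\tfrac k{k-1}f_1^{k-1}f_2+\tfrac1{k-1}f_2^k\ge0\qquad\mbox{for all }u,$$
and Lemma~\ref{slowpart}\,(b) gives $\int Y(u)\,\nus(v,du)\approx\beta_1^{1-k}-\beta_2^{1-k}$. For the times $u$ counted in the statement, Lemmas~\ref{pair}
and~\ref{slowpart}\,(c) give $f_1\approx b'/b\ge\vartheta^3$ and $f_2\approx0$. For these times the ratio of $Y$ and $(b'/b)^k$ is therefore $\approx1$.
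\end{proof}

Fix $0<\beta_0\le1/(10k^2)$. From now on $K$ and $c$, but not $\kappa$, may depend on $\beta_0$. Given a starting time $s_0$, let $L(v)=\log\ell(v)$ and measure the
response on side branches by
\begin{gather*}
\cB(v,\beta)=\int_{[s_0,v]}(b')^{k-1}(1-b')\,\1\{b\ge\beta\}\,\nus(v,du),\\
\cB(v)=\sup_{\beta_0\le\beta\le1}\frac{\cB(v,\beta)}{1-\beta+L(v)^{-1/4}} .
\end{gather*}

\begin{proposition}\label{key}
If $s_0$ is large enough, the following holds for every finite $t_*\ge s_0$. If
\begin{equation}\label{apriori}
\nu(v,[s_0,v])\le2k\qquad\mbox{for all }v\in[s_0,t_*],
\end{equation}
then $\cB(v)\le L(v)^{-1/8}$ for all $v\in[s_0,t_*]$.
\end{proposition}

We argue by contradiction. The supremum $M$ of $\cB(v)L(v)^{1/8}$ over $[s_0,t_*]$ is finite; suppose that $M>1$. Choose $t\in[s_0,t_*]$ at which this
quantity exceeds $M/2$, take $\ell=\ell(t)$ in our conventions, and put $B=ML^{-1/8}$. Then
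\begin{equation}\label{choice}
B\ge L^{-1/8},\qquad\cB(t)>B/2,\qquad\cB(v)\le B\,(L/L(v))^{1/8}\quad\mbox{for }v\in[s_0,t].
\end{equation}
By choosing $s_0$ large we can make $\ell$ as large as we wish. No constant below depends on $s_0$ or $t_*$.
\medskip

We first introduce coordinates. Let $\cS$ be the set of quiet times $u$ with $b(t,u)b'(t,u)\ge\vartheta$. For $u,v\in\cS$ put
$$\lambda(u)=b(t,u),\quad r(u)=\frac{b(t,u)}{b'(t,u)},\quad Z(u)=r(u)z(u),\quad r(u,v)=\ip{Z(u)}{Z(v)}^{1/2}.$$
Note that $\vartheta\le r(u)\le1/\vartheta$. Up to height $h(t,u)\wedge h(t,v)$, both $Z(u)$ and $Z(v)$ are $\approx z(t)$, and this common part has norm at least $\vartheta$.
It fixes the constant of proportionality in Lemma~\ref{pair}, so $Z(u)\approx Z(v)$ up to height $h(v,u)$. Hence
\begin{equation}\label{coord}
r(u,v)\approx r(v)\,b(v,u)\approx r(u)\,b'(v,u),\qquad r(t,u)\approx\lambda(u).
\end{equation}
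In particular $r(u,v)\preceq r(u)\wedge r(v)$, and $Z(u)\approx Z(v)$ if $u\in[v-\tau(v),v]$. Truncating at height $h(v,u)\wedge h(v,w)$ and using nonnegativity gives
\begin{equation}\label{ultra}
r(u,v)\wedge r(v,w)\preceq r(u,w).
\end{equation}
In these coordinates Lemma~\ref{window} states that, for $v\in\cS$ and $\vartheta/2\le r_1\le r_2\le r(v)$,
\begin{equation}\label{sumrule}
\int_\cS\frac{r(v)}{r(u)^k}\,\1\{r_1\le r(v,u)\le r_2\}\,\nus(v,du)\preceq r_1^{1-k}-r_2^{1-k}.
\end{equation}
So a subset of $\cS$ on which $r(v,\cdot)$ varies by a negligible amount has negligible $\nus(v,\cdot)$-mass.

Fix $\varrho=\ell^{-\kappa'}$, with $\kappa'$ so small that $\varrho^4$ dominates the errors in~\eqref{coord}, \eqref{ultra} and those of Section~\ref{sec.fast} at quiet times.
If $r(u,w)>r(v,w)+\varrho$, then $r(v,u)\approx r(v,w)$ by~\eqref{ultra}, and $u\notin[v-\tau(v),v]$. Thus, for all $v,w\in\cS$,
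\begin{equation}\label{approach}
\nu\big(v,\{u\in\cS\colon r(u,w)>r(v,w)+\varrho\}\big)\approx0 .
\end{equation}

Now fix $\beta\in[\beta_0/2,1-2\eta]$ and let
$$I=\{u\in\cS\colon\beta<\lambda(u)\le\beta+\eta\},\qquad S=\{u\in\cS\colon\lambda(u)>\beta+\eta\}.$$
On $I\cup S$ put $y(u)=\beta/r(u)\le b'(t,u)$. Let $\cN$ consist of the times which are not quiet, together with those $u\in\cS$ for which $\lambda(u)$ is within $2\varrho$
of $\beta$ or of $\beta+\eta$. Write $\nu_\cS(v,du)=\1_\cS(u)\nu(v,du)$.

\begin{lemma}\label{dominate}
For $0\le j\le n+1$ we have $\nu_\cS^j\nu(t,\cN)\approx0$.
\end{lemma}

\begin{proof}
By~\eqref{eqR} and~\eqref{eqC}, $\partial_tR\ge-KR$ and $\partial_tC\ge-KC$. Integrating~\eqref{eqR} over $[t',t'+1]$ therefore gives
$\int_u^{t'}\Sigma(t',v)R(v,u)\,dv\le KR(t'+1,u)$. For $v\in\cS\cap[0,t]$ we have $C(t+j,v)\ge ce^{-Kj}\vartheta$ by Lemma~\ref{slowpart}\,(d). By induction,
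$$\nu_\cS^j\nu(t,du)\le\exp\{K(j^2+j\sqrt L)\}\,\nu(t+j,du),$$
and the prefactor is $\ell^{o(1)}$. Since $\ell(t+j)\ge\ell/2$ and $z(t+j)\approx z(t)$, we have $\nu(t+j,\cN)\approx0$ by~\eqref{nonquiet} and~\eqref{sumrule}.
\end{proof}

Until the end of the proof of Proposition~\ref{key} all kernels are restricted to $[s_0,t]$, so that $\nu$ has mass at most $2k$. Define
$$W_I(v,du)=\1_I(u)\,y(u)^{k-1}\nu(v,du),\qquad W_S(v,du)=\1_S(u)\,y(u)^{k-1}\nu(v,du),$$
and, for $v\in I\cup S$,
$$\cP(v,du)=\frac{y(u)}{y(v)}\,(W_I+W_S)(v,du).$$
Write $\rho=r/\beta$, with one or two arguments, so that $\rho(v)=1/y(v)$. Let $V(v)=\rho(v)-1$. The fast part of $\cP(v,\cdot)$ has mass $\preceq\rho(v)^{1-k}$. For
$u\in I\cup S$ we have $1\preceq\rho(v,u)\preceq\rho(v)$, and~\eqref{sumrule} becomes
\begin{equation}\label{marks}
\cP\big(v,\{u\mbox{ slow},\ \rho_1\le\rho(v,u)\le\rho_2\}\big)\preceq\rho_1^{1-k}-\rho_2^{1-k}.
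\end{equation}
Hence $\cP(v,\cdot)$ has total mass $\preceq1$. Dividing by this uniform bound has a negligible effect over $n$ steps, so we may regard $\cP$ as the kernel of a Markov chain
$(u_i\colon i\ge0)$ with killing. Functions of the chain vanish, and events fail, after it is killed.

\begin{lemma}\label{renewal}
We have $\displaystyle\int_Iy(u)^{k-1}(1-y(u))\,\nu(t,du)\le K\eta\,\sup_{u\in I}\me_uV(u_n)+L^{-3}$.
\end{lemma}

\begin{proof}
Let $0\le\psi\le1$ and $f=W_I\psi$. We claim that, on $S$,
\begin{equation}\label{dyson}
W_I\psi\le(1+K\eta)\,W_SW_I(W_I\psi)+K\big[\vartheta^{1/(2k)}+\1_\cN+\nu(\cdot,\cN)+\nu_\cS\nu(\cdot,\cN)\big].
\end{equation}
Let $\gamma(u)=\ip{x(u)}{z(t)}$. By~\eqref{eqx} and Lemma~\ref{extremal}, for every $v$,
$$\nu(\gamma^k)(v)\le K\ip{x(v)}{Uz(t)\ok}\preceq K\gamma(v).$$
On $I$ we have $y\le K\gamma$. H\"older's inequality and~\eqref{apriori} thus give $f\preceq K\gamma^{1/2}$ and $\nu f\preceq K\gamma^{1/(2k)}$. In particular,
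\begin{equation}\label{far}
f+\nu f\le K\vartheta^{1/(2k)}\qquad\mbox{at quiet times outside }\cS .
\end{equation}

Choose $h$ with $|P_hz(t)|-\beta-\eta\in[\varrho/2,\varrho]$, and let $\tau=\ell^{\kappa_1a/8}$. Define the cutoff
$$\theta(v)=\Big(\varrho^{-2}\ip{m_\tau(v)}{(1-P_h)z(t)}-1\Big)_+\wedge1 .$$
Its derivative is at most $2/(\tau\varrho^2)$ in absolute value, which is negligible. By Proposition~\ref{fast} and Lemma~\ref{pair}, $\theta=0$ on $\cS\setminus S$, and $\theta=1$ on
$[v-\tau(v),v]$ for every $v\in S\setminus\cN$.

By~\eqref{eqR}, the kernel $R$ inverts the operator $\mathcal Lf=f'+\mu f-\int_{s_0}^{\,\cdot}\Sigma(\cdot,u)f(u)\,du$ on functions vanishing at $s_0$. Our $\mathcal Lf$ is supported on $I$,
where $\theta=0$. Computing $\mathcal L(\theta f)$ we obtain $\theta f\preceq\nu\Psi$, where
$$\Psi(v)=\int(C(v,u)/q)^{k-1}\,(\theta(v)-\theta(u))_+\,f(u)\,\nu(v,du).$$
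The function $\Psi$ is bounded, vanishes on $\cS\setminus S$, and is controlled by~\eqref{far} at quiet times outside $\cS$. Let $v\in S\setminus\cN$. Then neither the fast part nor $u\in S\setminus\cN$
contributes to $\Psi(v)$. The other times $u$ are of four kinds.
\begin{itemize}
\item Times in $\cN$ contribute at most $K\nu(v,\cN)$.
\item Quiet times outside $\cS$ contribute at most $K\vartheta^{1/(2k)}$, by~\eqref{far}.
\item If $u\in\cS$ and $\lambda(u)<\beta-2\varrho$, then $f(u)\approx0$ by~\eqref{approach} with $w=t$.
\item If $u\in I$, then $r(v,u)\approx\lambda(u)$ by~\eqref{ultra}. Lemma~\ref{slowpart}\,(d) gives
$$\frac{C(v,u)}q\approx\frac{\lambda(u)^2}{r(v)r(u)}\le(1+K\eta)\,y(v)y(u).$$
These times contribute $\preceq(1+K\eta)\,y(v)^{k-1}W_If(v)$.
\end{itemize}
This proves~\eqref{dyson}.

Iterate~\eqref{dyson} $n$ times, starting at $t\in S\setminus\cN$. Suprema grow by a factor of at most $e^{Kn}$. By Lemma~\ref{dominate} and the choice of $\vartheta$, the accumulated error is smaller than
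any power of $1/L$. As $n\eta\le1$, we obtain
$$W_I\psi(t)\le K\,W_S^nW_I(W_I^n\psi)(t)+L^{-4}.$$
Take $\psi=1-y=yV$. Then $W_I^n\psi(u)\le2y(u)\,\me_uV(u_n)$ on $I$. By~\eqref{sumrule}, $W_Iy\le K\eta y$ on $S\setminus\cN$, and Lemma~\ref{dominate} takes care of $\cN$. Finally
$W_S^ny(t)\le2$.
\end{proof}

We draw two consequences. Let $\bar V$ be the supremum of $\me_uV(u_n)$ over all admissible $\beta$ and all $u\in I$. To bound $\cB(t,\beta')$, cover $[\beta',1-\eta]$ by intervals
$(\beta,\beta+\eta]$ and use that $y\le b'(t,\cdot)\le Ky$ on $I$. The range $b>1-\eta$ contributes at most $K\eta^{1/2}$, by Lemma~\ref{window} and H\"older's inequality. Times outside $\cS$
contribute $\preceq K\vartheta$. Hence
\begin{equation}\label{Bbound}
\cB(t)\le K\bar V+KL^{-1/4}.
\end{equation}
Next, by H\"older's inequality and~\eqref{apriori},
\begin{equation}\label{crude}
\cP\rho(v)=\rho(v)\int_{I\cup S}y(u)^{k-1}\,\nu(v,du)\le3\rho(v)^{1/2}.
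\end{equation}
As $\rho\le K/\vartheta$, this gives $\me_u\rho(u_i)\le10$ for $i\ge n/2-1$. In particular $B\le K$, by~\eqref{choice} and~\eqref{Bbound}.

The next lemma is the counting argument.

\begin{lemma}\label{count}
Fix $A\ge1$ and a small $\epsilon>0$. If $\ell$ is large enough, then for all $u\in I$ and $n/2\le i\le n$,
$$\prob_u\big\{\ell(u_i)<\ell^A,\ V(u_i)>\epsilon B\big\}\le K\epsilon,$$
with $K$ independent of $A$ and $\epsilon$.
\end{lemma}

\begin{proof}
Say that a step of the chain \emph{approaches} $w\in\cS$ if it increases $\rho(\cdot,w)$ by more than $1/L$. By~\eqref{approach}, given the past, each step approaches a given $w$ with probability
at most $\ell^{-\kappa}$. Choose an integer $J>(6A+1)/\kappa$ and let $\epsilon'=\epsilon/J$. Put $n_0=0$, $\delta_0=\epsilon B$ and
$$n_{j+1}=\big\lceil10\,\delta_j^{-1}\log(1/\epsilon')\big\rceil,\qquad\delta_{j+1}=\epsilon'/n_{j+1}.$$
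For $j\le J$, the numbers $n_j$ and $1/\delta_j$ are $O(L^{1/8})$, with constants depending on $A$ and $\epsilon$. In particular $n_J\le n/2$. Let $v_j=u_{i-n_j}$. We show that, for $j<J$,
\begin{align}
\prob_u\big\{V(u_i)>\delta_0,\ \rho(v_j,u_i)<1+\delta_j\big\}&\le K\epsilon',\label{block1}\\
\prob_u\big\{\rho(v_{j+1},u_i)>1+\delta_j/2\big\}&\le K\epsilon'.\label{block2}
\end{align}

For $j=0$ the event in~\eqref{block1} is empty. Let $j\ge1$. By~\eqref{marks}, except with probability $Kn_j\delta_j=K\epsilon'$, every slow step from $v_j$ to $u_i$ has
$\rho(u_l,u_{l+1})>1+2\delta_j$. Suppose this is so. If $V(v_j)<\frac32\delta_j$, then all these steps are fast, and $V(u_i)\le2\delta_j\le\delta_0$. If $V(v_j)\ge\frac32\delta_j$, then
$1+\frac32\delta_j\preceq\rho(u_l,u_{l+1})$ for all these steps, fast or slow, and~\eqref{ultra} gives $\rho(v_j,u_i)\ge1+\delta_j$. This proves~\eqref{block1}.

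For~\eqref{block2} we may assume that no step after $v_{j+1}$ approaches $v_{j+1}$. As $n/L=o(\delta_j)$, the event then implies that
$\rho(v_{j+1},u_l)>1+\frac25\delta_j$ for $i-n_{j+1}\le l\le i$. By~\eqref{ultra}, all $n_{j+1}$ steps have $\rho(u_l,u_{l+1})>1+\delta_j/3$. Adding the fast mass to~\eqref{marks}, we see that
each step does so with conditional probability $\preceq(1+\delta_j/3)^{1-k}$. This proves~\eqref{block2}.

By~\eqref{cover} there is a deterministic set of at most $K\ell^{6A}$ times $w\in\cS$ such that $\ell(u_i)<\ell^A$ implies $Z(u_i)\approx Z(w)$ for one of them. Suppose that the event in the lemma occurs, but
none of those in~\eqref{block1} and~\eqref{block2}. Then $\rho(\cdot,w)$ increases by at least $\delta_j/3$ between $v_{j+1}$ and $v_j$, for every $j<J$. So at least $J$ steps
approach $w$. The probability that this happens for some $w$ is at most $K\ell^{6A}(n\ell^{-\kappa})^J$, which tends to zero.
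\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Split $V(u)=(\rho(v,u)-1)+(\rho(u)-\rho(v,u))$. By~\eqref{marks}, the first term and the fast part together contribute
$$\preceq\int_1^{\rho(v)}\rho^{1-k}\,d\rho\le\log(1+V(v))$$
to $\cP V(v)$. On the slow part,~\eqref{coord} gives $\rho(u)-\rho(v,u)\approx\rho(u)(1-b'(v,u))$, as well as $y(u)\preceq b'(v,u)$ and $y(v)\preceq b(v,u)$. If $V(v)\le35$, then $y(v)\ge1/36>\beta_0$, and we obtain
$$\cP V(v)\preceq V(v)-cV(v)^2+K\cB(v)\big(V(v)+L^{-1/4}\big).$$
If $V(v)>35$, then $\cP V(v)\le\frac23V(v)$ by~\eqref{crude}. By~\eqref{choice} we have $\cB(v)\le KB$ on $I\cup S$. Absorbing the term $K\cB(v)V$ into $cV^2$ when $V$ exceeds a large multiple of $\cB(v)$, we find in all cases
$$\cP V\preceq V-c\,\frac{V^2}{1+V}+K\cB\cdot(\cB\wedge V)+KBL^{-1/4}.$$

Fix a small $\epsilon>0$ and take $A=\epsilon^{-4}$. The third term is always at most $KB^2$. By~\eqref{choice} it is at most $K\epsilon B^2$ if $\ell(v)\ge\ell^A$ or $V(v)\le\epsilon B$.
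Let $\alpha_i=\me_uV(u_i)$, and recall that $\alpha_i\le10$ for $i\ge n/2$. Lemma~\ref{count} and Jensen's inequality give, for large $\ell$,
$$\alpha_{i+1}\le\alpha_i-c\,\alpha_i^2+K\epsilon B^2\qquad\mbox{for }n/2\le i<n .$$
It follows that $\alpha_n\le K\sqrt\epsilon\,B+K/n$. Now~\eqref{Bbound} yields $\cB(t)\le K\sqrt\epsilon\,B+KL^{-1/4}$. For $\epsilon$ small and $\ell$ large this
contradicts~\eqref{choice}.
\end{proof}

We now complete the proof of Theorem~\ref{main}, first removing the assumption~\eqref{apriori}. By~\eqref{subst} and Proposition~\ref{fast},
\begin{equation}\label{mulimit}
\int_{t-\tau(t)}^t\Sigma(t,u)\,du\to\Gamma(\chi_*),\qquad\mu(t)\to g(q)=\Gamma(\chi_*)+1/\chi_* .
\end{equation}
Suppose there is a first time $t_*$ with $\chi(t_*,s_0)=2k\chi_*$. Then~\eqref{apriori} holds. Write $(b')^{k-1}=(b')^k+(b')^{k-1}(1-b')$, and use~\eqref{nonquiet}, Lemma~\ref{slowpart}\,(d),
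Lemma~\ref{window} and Proposition~\ref{key}. This gives, as $s_0\uparrow\infty$,
\begin{align*}
\int_{[s_0,t_*]}\Big(\frac{C(t_*,u)}q\Big)^{k-1}\nus(t_*,du)&\le2k\beta_0+(k-1)\int_0^1b^{k-1}\,db+o(1)\\
&=1-\frac1k+2k\beta_0+o(1).
\end{align*}
By~\eqref{eqchi} and~\eqref{mulimit}, the derivative of $\chi(\cdot,s_0)$ at $t_*$ is then at most $-1+4k^2\beta_0+o(1)<0$, which is impossible. So, for large $s_0$, both~\eqref{apriori} and the conclusion of
Proposition~\ref{key} hold on $[s_0,\infty)$. Also $\nu(t,[0,s_0])\to0$ by Lemma~\ref{slowpart}\,(a). In particular $\chi(t,0)$ is bounded.

Let $\pi$ be any limit point, as $t\uparrow\infty$, of the image of $\nus(t,\cdot)$ under $(b(t,\cdot),b'(t,\cdot))$. Since $\beta_0$ can be arbitrarily small, $\pi$ gives no mass to $\{b>0,\,0<b'<1\}$. By
Lemma~\ref{window}, its restriction to $\{b>0,\,b'=1\}$ is at most $(k-1)\,db$. Testing Lemma~\ref{slowpart}\,(b) against $z(t)\ok$ gives
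$$\int(bb')^k\,d\pi=\sqrt{k/p}\,E_\infty-1=\frac{k-1}{k+1},$$
so this restriction equals $(k-1)\,db$.

It remains to exclude mass on $\{bb'=0\}$. Whatever this mass is, we now know that $\int_0^t\Sigma(t,u)\,du\to g(q)-1/(k\chi_*)$, and bounded sets of times $u$ do not contribute to the limit.
By~\eqref{eqchi}, the number $\Lambda=\limsup\chi(t,0)$ satisfies
$$g(q)\Lambda\le1+\Big(g(q)-\frac1{k\chi_*}\Big)\Lambda .$$
Hence $\Lambda\le k\chi_*$, and $\pi$ has total mass at most $k-1$. We have shown that
\begin{equation}\label{final}
\nus(t,\cdot)\circ\big(b(t,\cdot),b'(t,\cdot)\big)^{-1}\Longrightarrow(k-1)\,db\otimes\delta_1 .
\end{equation}
Under $\nus(t,\cdot)$ we have $C(t,\cdot)-q\,bb'\to0$ in measure. The slow part of the integral in Theorem~\ref{main} therefore converges to
$$\frac{(k-1)\chi_*}q\int_0^q\varphi(y)\,dy=\frac XT\int_0^q\varphi(y)\,dy .$$
The fast part converges to $T^{-1}\int_q^1\varphi(y)\,dy$, by~\eqref{subst} and Proposition~\ref{fast}. This completes the proof.\qed

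\section{Proof of Theorem~\ref{mult}}\label{sec.mult}

The point is that, by~\eqref{final}, the response lives on truncations of the single vector $z(t)$.

The fast part of $\nu(t,\cdot)$ gives vanishing mass to $\{C(t,\cdot)\le q\}$, because its image under $C(t,\cdot)$ converges to a multiple of Lebesgue measure on $[q,1]$. It therefore suffices to show that the
bounded integrand tends to zero in measure on $D_t$ under $\nus(t,\cdot)\otimes\nus(t,\cdot)$. All errors below are meant in this sense.

By~\eqref{final} and Lemma~\ref{pair},
$$z(u)=\frac{P_{h(t,u)}z(t)}{b(t,u)}+o(1),\qquad C(t,u)=q\,b(t,u)+o(1),$$
and likewise for $v$. As the projections $P_h$ are nested,
$$\ip{z(u)}{z(v)}=\frac{b(t,u)\wedge b(t,v)}{b(t,u)\vee b(t,v)}+o(1).$$
By Lemma~\ref{slowpart}\,(a), the times $u$, $v$ and their distance tend to infinity in measure. Hence $C(v,u)=q\ip{z(u)}{z(v)}+o(1)$. This follows from Lemma~\ref{slowpart}\,(d) if
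$|u-v|\ge\tau(u\vee v)$, and from Proposition~\ref{fast} and Lemma~\ref{slowpart}\,(a) otherwise. On $D_t$ we conclude that
$$C(t,v)\,C(v,u)=q^2\,b(t,u)+o(1)=q\,C(t,u)+o(1),$$
as required.\qed

\end{document}
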